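\documentclass[reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,natbib}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Prob}{\mathbf P}
\newcommand{\E}{\mathbf E}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\ball}{\mathcal B}
\newcommand{\F}{\mathcal F}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\M}{\mathcal M}
\newcommand{\state}{\mathcal X}
\newcommand{\og}{\overline\gamma}
\newcommand{\ip}[2]{\langle #1,#2\rangle}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Expansions for non-intersecting Brownian paths]{Asymptotic expansions for non-intersecting 3-dimensional Brownian paths}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We weight $k$ Brownian paths in $\R^3$ by the $\lambda$th power of the probability that a further path avoids them. We prove that the total weight and the weighted law have asymptotic expansions to all orders, with a discrete set of exponents. This identifies the optimal rate in the convergence theorem of Lawler and Vermesi. The expansion holds throughout the interior of the range of $\lambda$ where the intersection exponent is finite. We show that this range includes negative values and that the exponent is analytic on its interior.
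\end{abstract}

\maketitle

\section{Introduction}

Run $k$ independent Brownian motions in $\R^3$ from the origin to the sphere of radius $e^n$. Let $Z_n$ be the conditional probability that one more Brownian motion, started on the unit sphere, gets there without meeting them. For $\lambda>0$ there is a number $\xi=\xi(k,\lambda)$, the \emph{intersection exponent}, such that
\[ \E[Z_n^\lambda]=e^{-\xi n+o(n)}. \]
When $k=\lambda=1$ this is the probability that two paths are disjoint. In that case $\xi$ determines the dimension of the set of cut points \citep{Lcut}, and recent simulations give $\xi\approx.574$ \citep{Shi}.

Finer information comes from the law of the paths under the weight $Z_n^\lambda$, which converges to a quasi-invariant measure \citep{Lconc}. For $k=\lambda=1$, \citet{LV} proved that this law and the normalized total weight converge exponentially fast. They proposed to extend this to general $(k,\lambda)$ and to deduce that $\xi$ is analytic in $\lambda$, as \citet{LSW} had done in the plane. The program was completed for $\lambda>0$ by \citet{GLLLL}, by means of a boundary Harnack principle for the complement of a Brownian path. These proofs use couplings. They give the leading term and an error with some small exponent.

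Here we obtain all the terms. We prove that
\[ \E[Z_n^\lambda]=Qe^{-\xi n}+\sum_{\re\xi_j\le R}P_j(n)\,e^{-\xi_jn}+O(e^{-Rn})\qquad\text{for every }R, \]
where the $P_j$ are polynomials and the $\xi_j$ form a discrete set. The weighted law has an expansion with the same exponents, in variation norm. In the setting of \citet{LV}, the first correction gives the exact rate of convergence. We also go beyond $\lambda>0$. We prove that $Z_n$ has negative moments of exponential growth, and that the expansion and the analyticity of $\xi$ hold down to the point where such moments cease to exist. In particular $\xi$ is analytic at $\lambda=0$.

Two effects limit a coupling argument: the $k$ paths can return to small scales, and the avoiding path forgets its past only at a finite rate. We remove the first by exploring the paths in order of radius instead of time, in the spirit of \citet{Knight}. We remove the second by letting the transfer operator act on holomorphic functions of the state of the avoiding path, which gives compactness. That idea comes from \citet{Ru76,Ru79}, and the operator renewal equation we use is of the kind in \citet{Sarig}. Counting scales with a good boundary Harnack constant follows \citet{GLLLL}. The proof of negative moments adapts the binary trees of \citet{Rath} and the detours of \citet{DRS}.

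\section{Main result}

\subsection{Preliminaries}

Let $\ball_j$ be the open ball of radius $e^j$ about the origin. Its boundary is \emph{level $j$}, and the open region between levels $a$ and $b$ is the \emph{shell} $(a,b)$. For any path, $T_n$ is the hitting time of level $n$. We fix $k\ge1$ and independent Brownian motions $W^1,\dots,W^k$, the \emph{frozen paths}, and $X$, the \emph{walker}. Put
\[ \Gamma=\bigcup_iW^i[0,\infty),\qquad \Gamma_n=\bigcup_iW^i[0,T_n]. \]
We discard the null event that $\Gamma$ has positive two-dimensional Hausdorff measure. Thus $\Gamma$ has zero area on each level and disconnects no shell. The letter $c$ denotes positive constants that may change from line to line.

We quote three results. The first is the only one that is not classical.

\begin{lemma}[{\citealp[Theorem 1.5]{GLLLL}}]\label{bhp}
Let $O\subset\R^3$ be a domain and $O'\subset O$ compact. Almost surely there is $C<\infty$ such that, if $f,g$ are bounded positive harmonic functions in $O\setminus\Gamma$ that vanish continuously at the regular points of $\Gamma\cap O$, then $f(x)g(y)\le Cf(y)g(x)$ for all $x,y\in O'\setminus\Gamma$.
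\end{lemma}

\begin{lemma}[\citealp{Birk}]\label{birk}
On positive functions, let $d(f,g)$ be the essential oscillation of $\log(f/g)$. A positive linear map does not increase $d$. If its image has diameter $\Delta$, it contracts $d$ by the factor $\tanh(\Delta/4)$.
\end{lemma}

\begin{lemma}[Analytic Fredholm theorem; see \citealp{Stein}]\label{fred}
Let $B(z)$ be a holomorphic family of compact operators on a Banach space, defined in a disk about $0$, with $B(0)=0$. Then $(1-B(z))^{-1}$ is meromorphic in the disk, and its principal parts have finite rank.
\end{lemma}

\subsection{Intersection exponent}

An \emph{initial configuration} $\gamma$ consists of compact sets $K,K'\subset\overline\ball_0$, starting points in $\overline\ball_0$ for the frozen paths, and a law on $\overline\ball_0$ for the starting point of the walker. For real $n>0$ and real $\lambda$, let
\[ A_n=\{X[0,T_n]\cap(K\cup\Gamma_n)=\emptyset,\ \Gamma_n\cap K'=\emptyset\}, \]
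\[ Z_n=\Prob(A_n\mid W^1,\dots,W^k),\qquad q_n(\gamma)=\E[Z_n^\lambda;\,Z_n>0]. \]
In the \emph{standard} configuration $\gamma_0$, the sets $K,K'$ are empty, the frozen paths start at the origin, and the walker starts uniformly on level $0$. Define
\[ \lambda_*=\inf\Big\{\lambda:\ \limsup_{n\to\infty}n^{-1}\log q_n(\gamma_0)<\infty\Big\}\in[-\infty,0]. \]
For $\lambda<\lambda_*$ there is no finite exponent, so no expansion is possible.

\subsection{Notation and definitions}

Stop all $k+1$ paths at level $n$ and scale them by $e^{-n}$. Let $m\ge1$ be an integer. For each path, record the piece from its first visit to level $-m$ until its next visit to level $-m-1$, then the piece from its next visit to level $-m$, and so on until it stops. These pieces contain everything outside $\ball_{-m}$. An \emph{$m$-observable} is a bounded measurable function $F$ of these ordered lists. Let
\[ q_n(\gamma,F)=\E[Z_n^{\lambda-1}F;\,A_n], \]
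so that $q_n(\gamma,1)=q_n(\gamma)$. By scaling, $q_n(e^{-s}\gamma,F)=q_{n+s}(\gamma,F)$ for $s\ge0$.

The setting of \citet{LV} is $k=\lambda=1$. Let $\state$ be the set of pairs $\og=(\gamma^1,\gamma^2)$ of curves that run from the origin to their first visit to level $0$ and meet only at the origin. Such a pair is an initial configuration: $K=\gamma^1$, $K'=\gamma^2$, and $W^1,X$ start at the two tips. Let $\og_n$ be the extended pair scaled by $e^{-n}$, and $\mu_n(\og)$ its law given $A_n$. Let $\pi_m$ delete the part of each curve before its first visit to level $-m$. Theorem 2.9 of that paper provides $Q$, $\nu$ and an unspecified $\beta'>0$ such that $|e^{\xi n}q_n(\og)-Q(\og)|$ and the variation distance $\|\pi_{n/2}\mu_n(\og)-\pi_{n/2}\nu\|$ are $O(e^{-\beta'n})$, uniformly in $\og$.

\subsection{Results}

\begin{theorem}\label{main1}
Let $k\ge1$ and $\lambda>\lambda_*$. Allow every initial configuration $\gamma$ if $\lambda>0$, and take $\gamma=\gamma_0$ if $\lambda\le0$. There are a real number $\xi=\xi(k,\lambda)$, a function $Q\ge0$, a consistent family $\nu$ of probability laws for the recorded pieces, and a finite or infinite sequence of distinct complex numbers $\xi_j$ with $\re\xi_j>\xi$, such that the following holds.

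For each $R\ge\xi$, only finitely many $\xi_j$ have $\re\xi_j\le R$. For every $m$-observable $F$ and every real $n\ge5$,
\[ \Big|e^{\xi m}q_{n+m}(\gamma,F)-Q(\gamma)\nu(F)e^{-\xi n}-\sum_{\re\xi_j\le R}P_j(n;\gamma,F)e^{-\xi_jn}\Big|\le c\|F\|_\infty e^{-Rn}. \]
Here $P_j$ is a polynomial in $n$ of degree at most $d_j$, whose coefficients are linear in $F$ and bounded by $c\|F\|_\infty$. The constants do not depend on $\gamma,m,F,n$. Finally, $Q(\gamma)>0$ whenever $q_2(\gamma)>0$.
\end{theorem}

\begin{theorem}\label{main2}
For every $k\ge1$ we have $\lambda_*<0$, and $\xi(k,\cdot)$ is real analytic on $(\lambda_*,\infty)$.
\end{theorem}

\begin{theorem}\label{main3}
Let $k=\lambda=1$. Let $\beta$ be the least value of $\re\xi_j-\xi$ among those $j$ for which $P_j(\cdot\,;\og,F)\ne0$ for some $\og\in\state$ and some $F$. Then $0<\beta\le1$, and there are $c,d$ such that for all $\og\in\state$, $n\ge1$ and integers $0\le m\le n-1$,
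\[ |e^{\xi n}q_n(\og)-Q(\og)|\le c\,n^de^{-\beta n},\qquad
\|\pi_m\mu_n(\og)-\pi_m\nu\|\le c\,(n-m)^de^{-\beta(n-m)}. \]
The exponent is optimal: for some fixed $\og$ and $m$, the two left sides are not both $o(e^{-\beta n})$.
\end{theorem}

Section \ref{sec:est} contains the estimates on the frozen paths, including $\lambda_*<0$. Theorem \ref{main1} and the rest of Theorem \ref{main2} are proved in Section \ref{sec:proof}, and Theorem \ref{main3} in Section \ref{sec:inv}.

\section{Estimates for the frozen paths}\label{sec:est}

\subsection{A Markov chain in the radial direction}

Let $j\ge0$ be an integer, or any integer if the frozen paths start at the origin. Cut each frozen path at its first visit to level $j+1$, its next visit to level $j$, its next visit to level $j+1$, and so on. The pieces that end on level $j+1$ are \emph{$j$-inner}. The others, including the last infinite piece, are \emph{$j$-outer}. Let $\F_j$ be generated by the ordered lists of $j$-inner pieces. Let $\eta_j$ be the lists of cut points, and $N_j$ the total number of cut points on level $j$.

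The parts that are both $j$-inner and $(j-1)$-outer run from level $j$ to level $j\pm1$. Let $\omega_j$ be their ordered lists. We scale $\eta_j$ and $\omega_j$ by $e^{-j}$. Note that $\F_j=\F_{j-1}\vee\sigma(\omega_j)$, that $\eta_j$ is a function of $\omega_j$, and that $\omega_a,\dots,\omega_b$ determine $\Gamma$ in the shell $(a,b)$.

Given $\F_j$, the $j$-outer pieces are independent Brownian motions, each conditioned to hit level $j$ at a given point or never to hit it. Their law depends only on $\eta_j$, so $(\omega_j)$ is a homogeneous Markov chain. For paths started at the origin it is stationary, and we then write $\Prob_*$ for its law.

\begin{lemma}\label{chain}
There are $c<\infty$ and $\epsilon_0>0$, not depending on the starting points, such that the following hold.

\textup{(a)} Given $\F_j$, the law of $(\omega_i)_{i\ge j+2}$ has a density with respect to its $\Prob_*$-law that is positive and at most $c^{N_j+1}$. Also, $\Prob(N_{j+1}=0\mid\F_j)\ge c^{-N_j-1}$.

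\textup{(b)} $\E\exp\{\epsilon_0(N_1+\dots+N_t)\}\le c^t$ for all $t\ge1$.
\end{lemma}

\begin{proof}
The successive integer levels visited by a path form a random walk that steps up with probability $e/(e+1)$. Hence each path contributes $i$ to $N_j$ with probability $(1-e^{-1})e^{-i}$. Given $N_0,\dots,N_j$, the variable $N_{j+1}$ is a sum of $N_j+k$ independent variables that equal $i$ with probability $e(e+1)^{-i-1}$. With $\varphi=e/(e-1)<2$, the product $\prod_{j=1}^t2^{N_j}\varphi^{-N_{j-1}-k}$ is therefore a martingale. It follows that $\E(2/\varphi)^{N_1+\dots+N_t}\le\varphi^{kt}\,\E\varphi^{N_0}$, which proves (b).

The density of $\eta_{j+1}$ given $\eta_j$ is a sum, over the possible orders of the pieces in $\omega_{j+1}$, of products of Poisson kernels, divided by the kernels that normalize the conditioned pieces. It is positive. The points of $\eta_j$ enter at most $3N_j+k$ factors of each term. Each of these factors is a kernel between adjacent levels and is bounded above and below. So moving the points of $\eta_j$, while keeping their number on each path, changes the density by a factor at most $c^{N_j+1}$. These numbers have $\Prob_*$-probability at least $c^{-N_j-1}$. Given them, $N_{j+1}=0$ has $\Prob_*$-probability $(e/(e+1))^{N_j+k}$. Averaging over the points proves (a), since the law of $(\omega_i)_{i\ge j+2}$ given $\F_{j+1}$ depends only on $\eta_{j+1}$.
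\end{proof}

\subsection{Negative moments}

\begin{proposition}\label{neg}
There are $\epsilon>0$ and $c<\infty$ such that $\E[Z_n^{-\epsilon}]\le c^n$ for the configuration $\gamma_0$ and all $n\ge1$. In particular, $\lambda_*<0$.
\end{proposition}

Let $O_j$ be the ball with center $(e^{j-1/2},0,0)$ and radius $e^j/100$. Given constants $\delta$ and $C$, call two points \emph{$t$-linked} if they are joined by a curve of length at most $C$ whose $\delta/t$-neighborhood lies in the shell $(-1,1)$ and misses $\Gamma$. Let $\tau_0$ be the least positive integer $t$ for which at least $9/10$ of the pairs in $O_0\times O_1$, by volume, are $t$-linked. Define $\tau_j$ by scaling. It is a function of $\omega_{j-1},\omega_j,\omega_{j+1}$.

\begin{lemma}\label{link}
One can choose $\delta$ and $C$ so that $\Prob_*(\tau_0>t)\le ce^{-t}$.
\end{lemma}

\begin{proof}
Let $t$ be a large integer. Take $x,y$ in the concentric doubles of $O_0,O_1$. In the plane through the origin perpendicular to $y-x$, take the points of a square grid of mesh $t^{-1/2}$ that lie within $1/100$ of the origin. Index them by a set $I\subset\Z^2$, so that $|I|\asymp t$. Translating $[x,y]$ by these points gives parallel segments indexed by $I$. We will show, uniformly in $x,y$, that
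\begin{equation}\label{segs}
\Prob_*\{\text{at least $|I|/1280$ segments have ends that are not $t$-linked}\}\le ce^{-t}.
\end{equation}
This suffices. The translations preserve $y-x$ and volume, and the doubled balls have $64$ times the product volume. So if $\tau_0>t$, the event in \eqref{segs} occurs for a fraction at least $1/1280$ of the pairs $(x,y)$, and Markov's inequality applies.

Rescale so that the segments have length $t$. Regard each as $[0,t]\times\{0\}$ in its own planar copy of $\Z^2$, where we use the maximum norm. Call a site \emph{$0$-bad} if $\Gamma$ comes within $2\delta$ of one of its four edges. Put $r_0=1$ and $r_{l+1}=2^{l+7}r_l$. Call a site \emph{$(l+1)$-bad} if within distance $r_{l+1}$ of it there are two $l$-bad sites more than $10r_l$ apart. Let $i$ be the least integer with $2^i\ge\log t$, so that $r_i=t^{o(1)}$. A segment is \emph{obstructed at order $l<i$} if an $l$-bad site lies within $11r_l$ of one of its ends. It is \emph{obstructed at order $i$} if it contains an $i$-bad site.

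We first show that the ends of an unobstructed segment are linked. Suppose $l<i$ and the ends are joined by a lattice path with no $(l+1)$-bad site. Let $z$ be its first $l$-bad site. Every $l$-bad site within $r_{l+1}$ of $z$ is within $10r_l$ of $z$. So the boundary of the square of radius $11r_l$ about $z$ has no $l$-bad site, and both ends lie outside the square. Replace the part of the path between its last visit to this boundary before $z$ and its last visit overall by an arc of the boundary. This adds at most $88r_l$ steps. The next $l$-bad site is farther than $r_{l+1}$ from $z$, and we repeat the operation there. We obtain a path with no $l$-bad site, within $11r_l$ of the old one, and longer by a factor at most $1+176r_l/r_{l+1}$. Start from the segment and do this for $l=i-1,\dots,0$. The result has no $0$-bad site, has length $O(t)$, and stays within $o(t)$ of the segment, as required.

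Now suppose that $|I|/1280$ segments $v\in I$ are obstructed, at orders $l(v)$. Unfolding the definition, an $l$-bad site yields $2^l$ sites that are $0$-bad and lie within $2r_l$ of it. We call them \emph{leaves}. Leaves in the two branches below a $(j+1)$-bad site are at least $6r_j$ apart. For a given segment and order $l$ there are at most $c^{2^l}$ possible sets of leaves, because $\sum_j2^{-j}\log r_j<\infty$ and $t\le e^{2^i}$.

Apply Vitali's covering lemma to the disks with centers $v$ and radii $2^{l(v)/2}$. It selects segments whose disks are disjoint and whose total number of leaves $N=\sum2^{l(v)}$ satisfies $c_1t\le N\le ct$. If $z$ is a leaf of the selected segment $v$, the sum over the other selected leaves satisfies
\[ \sum_{z'\ne z}\frac1{|z-z'|}\le\sum_j\frac{2^j}{6r_j}+c\sum_{v'\ne v}\frac{2^{l(v')}}{\sqrt t\,|v-v'|}\le c+\frac c{\sqrt t}\int_{\{u\in\R^2:\,|u|\le\sqrt t\}}\frac{du}{|u|}\le c . \]
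Line segments are polar. So a Brownian motion at distance $r\ge3$ from a site comes within $2\delta$ of its edges with probability at most $\epsilon(\delta)/r$, where $\epsilon(\delta)\to0$ as $\delta\to0$. Having done so at one leaf, it later does so at another with probability at most $\epsilon_1=c\,\epsilon(\delta)$. By the strong Markov property, a given family of $N$ leaves as above is entirely $0$-bad with probability at most $(N+1)^k\epsilon_1^{N-k}$. Summing over families bounds the left side of \eqref{segs} by
\[ c\,t^k\epsilon_1^{c_1t/2-k}\Big(1+\sum_{l\ge0}c^{2^l}\epsilon_1^{2^l/2}\Big)^{|I|}, \]
which is $O(e^{-t})$ if $\delta$ is small.
\end{proof}

\begin{proof}[Proof of Proposition \ref{neg}]
We may take $n$ to be an integer. Let $f(x)$ be the probability that the walker from $x$ reaches level $n$ before $\Gamma$, and let $m_j$ be a median of $\log f$ on $O_j$. At least a quarter of the pairs $(x,y)\in O_j\times O_{j+1}$ have $\log f(x)\le m_j$ and $\log f(y)\ge m_{j+1}$, so one such pair is linked. Harnack's inequality along the link gives $m_j\ge m_{j+1}-c\tau_j$ for $j<n$. A link from $O_n$ to $O_{n+1}$ crosses level $n$, and forcing the walker to follow it gives $m_n\ge-c\tau_n$. Since $f\le cZ_n$ on $O_0$, we get $-\log Z_n\le c(\tau_0+\dots+\tau_n)$.

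Lemmas \ref{chain}(a) and \ref{link} and Jensen's inequality give $\E[e^{\epsilon\tau_j}\mid\F_{j-3}]\le e^{c\epsilon(N_{j-3}+1)}$ for $\epsilon\le1/2$. Hence the product of $\exp\{\epsilon\tau_j-c\epsilon(N_{j-3}+1)\}$, over $0\le j\le n$ in one residue class modulo $4$, has mean at most $1$. For small $\epsilon$, H\"older's inequality and Lemma \ref{chain}(b) now give $\E\exp\{(\epsilon/8)\sum_{j=0}^n\tau_j\}\le c^n$.
\end{proof}

\subsection{Nice levels}

Identify each level with the unit sphere, carrying normalized area. We write $\|\cdot\|$ for the $L^2$ norm of a function or of a kernel, and $\ip fg=\int fg$. Densities multiply kernels from the left. For $a+1\le j\le b-1$, start the walker on level $j$ and stop it when it leaves the shell $(a,b)$. Let $V(a,j,b)$ and $D(a,j,b)$ be the densities of its exit point on levels $b$ and $a$, on the event that it has avoided $\Gamma$. These kernels are positive almost everywhere. Comparison with the Poisson kernels of a ball and of its exterior gives
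\begin{equation}\label{poisson}
V(a,j,b)\le4,\qquad D(a,j,b)\le4e^{a-j}.
\end{equation}
Write $V_j=V(j-1,j,j+1)$ and $D_j=D(j-1,j,j+1)$. A function on level $j$ is \emph{incoming} if it has the form $fV_{j-1}$, and \emph{outgoing} if it has the form $V_jf+D_jf'$, with $f,f'\ge0$ in $L^2$.

From now on fix $\lambda>\lambda_*$. If $\lambda\le0$, also fix $\lambda'\in(\lambda_*,\lambda)$ and $\kappa>0$ such that $\E[Z_n^{\lambda'}]\le e^{\kappa n}$ for $\gamma_0$ and $n\ge1$. Let $Y_{j,n}$ be the $L^2$ norm, over starting points on level $j$, of the probability that the walker reaches level $n$ before hitting level $j-1$ or $\Gamma_n$. It is a function of $(\omega_i)_{i\ge j-1}$ and decreases in $n$.

Given $M\ge2$, call level $j$ \emph{nice} if
\begin{itemize}
\item[(N1)] $N_{j+1}\le M$;
\item[(N2)] $\|u\|\,\|s\|\le M\ip us$ for all incoming $u$ and outgoing $s$ on level $j$;
\item[(N3)] in the case $\lambda\le0$, $\E[Y_{j,j+n}^{\lambda'}\mid\F_{j+1}]\le Me^{(\kappa+1)n}$ for all integers $n\ge1$.
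\end{itemize}
This event is determined by $\omega_{j-2},\dots,\omega_{j+1}$.

\begin{lemma}\label{nice}
$\Prob_*\{\text{level $j$ is nice}\}\to1$ as $M\to\infty$.
\end{lemma}

\begin{proof}
This is clear for (N1). Apply Lemma \ref{bhp} to the shells $(j-2,j)$ and $(j-1,j+1)$ and their middle levels. Up to a random factor, it shows that $V_{j-1}f$ is comparable to $\ip1{V_{j-1}f}V_{j-1}1$ for all $f\ge0$. So every incoming function is comparable to a multiple of $1V_{j-1}$. Likewise, every outgoing function is comparable to a multiple of $V_j1$. Both of these functions are bounded and positive almost everywhere, so (N2) holds for some finite $M$.

A walker started on level $0$ makes on average fewer than two passages from level $0$ to level $1$, and each ends with density at most $4$. Considering the last passage before $T_n$ shows that $Z_n\le8Y_{1,n}$ for $\gamma_0$. By stationarity and Markov's inequality, (N3) fails with probability $O(1/M)$.
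\end{proof}

Given a large integer $L$, set $b_0=0$ and let $b_{i+1}$ be the $L$th nice level in $[b_i+5,\infty)$. We call $b_1,b_2,\dots$ \emph{renewals}. Put $a_{i+1}=b_i+3$ and define the \emph{block}
\[ \theta_{i+1}=(\omega_{a_{i+1}},\dots,\omega_{b_{i+1}+1}),\qquad|\theta_{i+1}|=b_{i+1}-b_i. \]
Let $\Omega$ be the set of possible blocks and $\Pi$ the $\Prob_*$-law of $\theta_1$. We write $\theta,a,b$ for a block and its levels, and $\theta',a',b'$ for the next ones. Note that $b-a\ge L$.

Given $\F_{b+1}$, the law of the later $\omega_j$ depends only on $\theta$, and we denote it by $\Prob_\theta$. The block $\theta'$ is a function of $(\omega_j)_{j\ge b+3}$. So (N1) and Lemma \ref{chain}(a) show that
\begin{equation}\label{equiv}
\text{the $\Prob_\theta$-law of $\theta'$ has a $\Pi$-density with values in $(0,c^{M+1}]$.}
\end{equation}

\begin{lemma}\label{tail}
Let $R'>0$. If $M$ is large enough, then for every $L$ there is $c$ such that $\Prob(b_1>t)\le ce^{-R't}$ and $\Prob_\theta(|\theta'|>t)\le ce^{-R't}$ for all $t$, $\gamma$ and $\theta$.
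\end{lemma}

\begin{proof}
By \eqref{equiv} it is enough to prove the first bound. If $t\ge2L$ and $b_1>t+4$, then at least $t/2$ of the levels $j=5,\dots,t+4$ are not nice. By Lemma \ref{chain}(b) we can choose $N^*$ so that, with probability at least $1-e^{-R't}$, fewer than $t/4$ of these $j$ have $N_{j-4}>N^*$. On that event, some residue class modulo $5$ contains $t/20$ levels that are not nice and have $N_{j-4}\le N^*$. For a given $j$ this property is $\F_{j+1}$-measurable. Its probability given $\F_{j-4}$ is at most $\delta_M=c^{N^*+1}\Prob_*\{j\text{ is not nice}\}$. So this case has probability at most $5\cdot2^t\delta_M^{t/20}$, and $\delta_M\to0$ by Lemma \ref{nice}.
\end{proof}

\section{Proof of Theorem \ref{main1}}\label{sec:proof}

For $\lambda\le0$ we allow all the configurations $e^{-s}\gamma_0$, $s\ge0$, with constants that may depend on $s$. Proposition \ref{neg} and Jensen's inequality give $q_n(\gamma_0)\ge e^{-c_0n}$ for some $c_0$ and all $n\ge1$. Fix $R_1>\max(R,c_0)$. We will choose $M$ large in terms of $R_1$, and then $L$ large in terms of $M$. Constants may depend on these choices unless we say otherwise.

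\subsection{Preliminary estimates}

For a block $\theta$, let $G=V(a,a+1,b)$ and $\psi=1G/\|1G\|$. The function $\psi$ depends only on $\theta$ and is incoming on level $b$.

\begin{lemma}\label{mix}
There is $\epsilon=\epsilon(M,L)$, tending to $0$ as $L\to\infty$, such that every $u=fG$ with $f\ge0$ satisfies
\[ |u-\ip u\psi\psi|\le\epsilon\ip u\psi\psi. \]
\end{lemma}

\begin{proof}
We have $G=G_{a+1}\cdots G_{b-1}$ with $G_j=V(a,j,j+1)$. Let $j\in[a+2,b-1]$ be nice, and let $f,f'\ge0$. Decomposing at the last and at the first change of level shows that $fG_{j-1}$ is incoming and $G_jf'$ is outgoing. By (N2),
\[ M^{-1}\|fG_{j-1}\|\,\|G_jf'\|\le\ip{fG_{j-1}G_j}{f'}\le\|fG_{j-1}\|\,\|G_jf'\|. \]
So the image of $G_{j-1}G_j$ has diameter at most $2\log M$. There are at least $(L-1)/2$ nonadjacent such levels. By Lemma \ref{birk}, the oscillation of $\log(u/\psi)$ tends to $0$ uniformly as $L\to\infty$. Since $\ip u\psi$ is a weighted average of $u/\psi$, the claim follows.
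\end{proof}

The lemma applies to the hitting density on level $b$ of any walker that starts in $\overline\ball_a$ and avoids $\Gamma$, whatever other killing it undergoes in $\overline\ball_a$. To see this, decompose at its last passage from level $a$ to level $a+1$.

Let $u$ be the density of the walker's first hit on level $b$, on the event that it has avoided $K\cup\Gamma$. Let $H$ be the corresponding kernel for a walker started on level $a$. If $u\ne0$, write $u=\ip u\psi(\psi+\phi)$ and call $\sigma=(\phi,H)$ the \emph{state} of the walker. We now allow $\phi$ and $H$ to be arbitrary complex square integrable functions, with the norm
\[ \|\sigma\|=\max\{8M\|\phi\|,\ \|H\|/50\}. \]
Let $\D$ be the open unit ball of this separable Banach space, and $\D_0$ the closed ball of radius $1/10$. For large $L$ the actual state lies in $\D_0$, by Lemma \ref{mix} and the Poisson kernel bound $H\le4$.

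Fix the frozen paths. Put $D=D(a,b,b')$ and $V=V(a,b,b')$, and for $\sigma\in\D$ define
\begin{gather*}
v=(\psi+\phi)(1-DH)^{-1},\qquad\zeta=\ip{vV}{\psi'},\qquad w=\ip{\psi V}{\psi'}>0,\\
\phi'=\zeta^{-1}vV-\psi',\qquad H'=V(a,a',b')+D(a,a',b')H(1-DH)^{-1}V.
\end{gather*}
Cutting the walker at its alternate visits to levels $b$ and $a$ shows the following. If $\sigma$ is its state at $b$, then $\sigma'=(\phi',H')$ is its state at $b'$, and $\ip{u'}{\psi'}=\ip u\psi\,\zeta$.

\begin{lemma}\label{map}
For large $L$, the map $\sigma\mapsto(\zeta,\sigma')$ is holomorphic on $\D$ and satisfies $|\zeta/w-1|\le1/4$ and $\sigma'\in\D_0$. The set $\{\sigma':\sigma\in\D\}$ is relatively compact.
\end{lemma}

\begin{proof}
By \eqref{poisson}, $\|DH\|\le200e^{-L}$, so $\|v-\psi\|\le1/(4M)$ for large $L$. By (N2), every outgoing $s$ on level $b$ satisfies
\begin{equation}\label{relative}
\ip{|v-\psi|}s\le\tfrac14\ip\psi s.
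\end{equation}
Taking $s=V\psi'$ gives the bound on $\zeta$. Lemma \ref{mix} for the block $\theta'$ applies to the rows of $V$, since $b<a'$. Hence
\[ |vV-\zeta\psi'|\le\epsilon\ip{|v|}{V\psi'}\psi'\le\tfrac54\epsilon w\psi', \]
and $\|\phi'\|\le2\epsilon$. Also $\|H'\|\le4+1600e^{-L}$. Thus $\sigma'\in\D_0$ for large $L$.

Finally, $v$ and the operator $H(1-DH)^{-1}$ range over bounded sets, while $V$ and $D(a,a',b')$ are fixed Hilbert--Schmidt kernels. Approximating these two by kernels of finite rank proves relative compactness.
\end{proof}

\subsection{The transfer operator}

Let $\A$ be the Banach space of bounded measurable functions on $\Omega\times\D$ that are holomorphic in $\sigma$, with the supremum norm. Using the principal branch of the power, define
\begin{align*}
\T_tf(\theta,\sigma)&=\E_\theta\big[\zeta^\lambda f(\theta',\sigma');\ |\theta'|=t\big],\\
\alpha_t(f)&=\E\big[\ip u\psi^\lambda f(\theta_1,\sigma_1);\ b_1=t,\ u\ne0,\ \Gamma\cap K'=\emptyset\big].
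\end{align*}
In the second line $u,\psi,\sigma_1$ refer to the first renewal. Only $\alpha_t$ depends on $\gamma$.

We express $q_{n+m}(\gamma,F)$ through these objects. Let $\ell=\lfloor n\rfloor-4$. Let $\mathcal N$ be the event that no frozen path returns to level $n+m-1$ after $T_{n+m}$. It has probability $p_0=(1-e^{-1})^k$ and is independent of the stopped paths, so we may condition on it. On $\mathcal N$, the sets $\Gamma$ and $\Gamma_{n+m}$ agree in $\ball_n$.

Suppose $b=\ell-t$ is the last renewal not exceeding $\ell$. Define $D,V,v$ as before, with $n+m$ in place of $b'$ and $\Gamma_{n+m}$ in place of $\Gamma$. The function $s=V1$ is outgoing on level $b$. On $\{u\ne0,\ \Gamma\cap K'=\emptyset\}$ we have
\[ Z_{n+m}=\ip u\psi\ip vs,\qquad\E[F1_{A_{n+m}}\mid W^1,\dots,W^k]=\ip u\psi\,J(\sigma), \]
where $J$ is defined as follows. Cut the walker at its alternate visits to levels $b$ and $a$. The observable $F$ depends on the walker only through the pieces that start on level $b$, and on the frozen paths only through their $(b+1)$-outer pieces. Write each term of $\ip vs=\sum_i\ip{(\psi+\phi)(DH)^i}s$ as an integral over the cut points. To get $J$, insert in each integral the conditional mean of $F$ given the frozen paths, the cut points, and that the pieces starting on level $b$ avoid $\Gamma_{n+m}$.

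This defines $J$ as a holomorphic function on $\D$. Applying \eqref{relative} to $(|\phi|,|H|)$ gives $|J|\le\frac54\|F\|_\infty\ip\psi s$. Put
\[ g_t(\theta,\sigma)=p_0^{-1}\E_\theta\big[\ip vs^{\lambda-1}J(\sigma);\ \mathcal N,\ |\theta'|>t\big]. \]
It depends on $F$, $m$ and the fractional part of $n$, but not on $\ell$. By \eqref{relative},
\begin{equation}\label{gbound}
|g_t(\theta,\sigma)|\le c\|F\|_\infty\E_\theta\big[\ip\psi s^\lambda;\ \mathcal N,\ |\theta'|>t\big].
\end{equation}
Let $r_\ell$ be the contribution to $q_{n+m}(\gamma,F)$ of the event $b_1>\ell$. Write $\T(z)=\sum_t\T_tz^t$, and define $\alpha(z),g(z),r(z)$ in the same way. Fix the fractional part of $n$. Summing over the renewals up to $\ell$ gives the identity of power series
\begin{equation}\label{renewal}
\sum_{\ell\ge1}q_{n+m}(\gamma,F)z^\ell=\alpha(z)\,\U(z)\,g(z)+r(z),\qquad\U(z)=(1-\T(z))^{-1}.
\end{equation}

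\begin{lemma}\label{bounds}
If $M$ is large enough, then
\[ \|\T_t\|+\|\alpha_t\|\le ce^{-R_1t},\qquad\|g_t\|+|r_t|\le c_m\|F\|_\infty e^{-R_1t}. \]
There is also $p'<\infty$ such that
\begin{equation}\label{Lp}
\|\T_tf\|\le c_t\,\big\|\sup\nolimits_\sigma|f(\cdot,\sigma)|\big\|_{L^{p'}(\Pi)}.
\end{equation}
The bounds on $\T_t$ remain valid if $\lambda$ varies in a small complex neighborhood, with the nice levels unchanged.
\end{lemma}

\begin{proof}
For $\lambda>0$ all the weights are bounded, and we apply Lemma \ref{tail} and \eqref{equiv}.

Let $\lambda\le0$. Lemma \ref{mix} and (N2) give $2w\ge\|\psi V\|\ge\ip\psi{V1}\ge M^{-1}\|V1\|$. If $N_{b'+2}=0$, then $\Gamma$ agrees with $\Gamma_{b'+3}$ in $\ball_{b'}$, so $\|V1\|\ge Y_{b,b'+3}$. This event has probability at least $c$ given $\F_{b'+1}$, by (N1) and Lemma \ref{chain}(a). Since $w$ is $\F_{b'+1}$-measurable, (N3) yields
\[ \E_\theta[w^{\lambda'};|\theta'|=t]\le c\,\E_\theta[Y_{b,b+t+3}^{\lambda'}]\le ce^{(\kappa+1)t}. \]
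In the same way, at the first renewal $2\ip u\psi\ge Z_{b_1+3}$ if $N_{b_1+2}=0$. For $g_t$ we use \eqref{gbound} and $\ip\psi s\ge M^{-1}Y_{b,n+m}$, and for $r_t$ we use $Z_{n+m}$ itself. So in all four cases the $\lambda'$th power of the weight has mean at most $ce^{(\kappa+1)t}$, with $c$ depending on $m$ in the last two.

Choose $p>1$ with $p\lambda>\lambda'$, and let $p'$ be its conjugate exponent. The weights are bounded above. H\"older's inequality and Lemma \ref{tail} therefore give the decay rate $R'/p'-(\kappa+1)/p$. Since $\kappa$ and $p$ do not depend on $M$, this exceeds $R_1$ for a suitable $R'$. H\"older's inequality and \eqref{equiv} give \eqref{Lp}. The argument works for nearby complex exponents because $\arg\zeta$ is bounded.
\end{proof}

\begin{proposition}\label{compact}
Every product $\T_{t_1}\T_{t_2}\T_{t_3}$ is compact. The function $\U(z)$ is meromorphic in $|z|<e^{R_1}$, with principal parts of finite rank.
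\end{proposition}

\begin{proof}
Let $(f_i)$ be bounded in $\A$. By Cauchy's estimate the $f_i$ are uniformly Lipschitz in $\sigma$ on $\D_0$. Pass to a subsequence along which $f_i(\cdot,\sigma)$ converges weak-$*$ in $L^\infty(\Pi)$ for each $\sigma$ in a countable dense subset of $\D_0$.

Fix $(\theta,\sigma)$, and approximate the random variable $\sigma'$ uniformly by one with values in that subset. By \eqref{equiv}, this approximates $\T_{t_3}f_i(\theta,\sigma)$, uniformly in $i$, by a sum $\sum_j\int f_i(\cdot,\sigma^j)\rho_j\,d\Pi$ with $\sum_j\|\rho_j\|_{L^1(\Pi)}<\infty$. Such a sum converges as $i\to\infty$. So $\T_{t_3}f_i$ converges pointwise to some $f$, and $f\in\A$ by Vitali's convergence theorem.

The functions $e_i=\T_{t_3}f_i-f$ tend to $0$ uniformly on compact subsets of $\D_0$, for each block. Lemma \ref{map} and dominated convergence give $\sup_\sigma|\T_{t_2}e_i(\theta,\sigma)|\to0$ for each $\theta$. Then \eqref{Lp} gives $\|\T_{t_1}\T_{t_2}e_i\|\to0$, which proves compactness.

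Hence $\T(z)^3$ is compact for $|z|<e^{R_1}$. Now apply Lemma \ref{fred} and the identity $\U=(1+\T+\T^2)(1-\T^3)^{-1}$.
\end{proof}

\subsection{The leading pole}

If $\sigma$ is real, then $\sigma'$ is real and $\zeta>0$. So $\T_t$ preserves nonnegativity at real states.

Fix the frozen paths, and iterate the maps of Lemma \ref{map} from two states. After one step both lie in $\D_0$. By Cauchy's estimate, on $\D_0$ the map $\sigma\mapsto\sigma'$ is $\frac19$-Lipschitz and $\log(\zeta/w)$ is uniformly Lipschitz. Thus the two trajectories approach each other geometrically, and the two products of the weights $|\zeta|^\lambda$ agree up to a bounded factor. In particular, for all $\sigma\in\D$ and all real $\tilde\sigma\in\D$,
\begin{equation}\label{distort}
|\T_{t_1}\cdots\T_{t_i}f(\theta,\sigma)|\le c\|f\|\,\T_{t_1}\cdots\T_{t_i}1(\theta,\tilde\sigma),
\end{equation}
where $c$ does not depend on $i,t_1,\dots,t_i$.

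\begin{proposition}\label{pf}
There is $z_0\in(0,e^{R_1})$ such that the only pole of $\U$ in $|z|\le z_0$ is a simple pole at $z_0$. The powers of $\T(z_0)$ are bounded, and its fixed vectors are the multiples of a function $h$ that is positive at real states. Moreover,
\[ \lim_{z\to z_0}(z_0-z)\,\U(z)f=h^*(f)\,h, \]
where $h^*(f)>0$ whenever $f(\theta,\sigma)\ge f_0(\theta)>0$ at all real states for some measurable $f_0$.
\end{proposition}

\begin{proof}
By \eqref{renewal} and $R_1>c_0$, there is a pole. Let $z_0$ be the least modulus of a pole, and put $\T=\T(z_0)$. For $|z|<z_0$, \eqref{distort} gives $\|\U(z)\|\le c\|\U(|z|)1\|$. So $z_0$ is a pole of $\U(z)1$, say of order $d$. Let
\[ h=\lim_{z\uparrow z_0}(z_0-z)^d\,\U(z)1,\qquad h_0(\theta)=h(\theta,0). \]
Then $\T h=h\ne0$. By \eqref{distort}, $|h|\le ch_0$ everywhere and $h\ge h_0/c\ge0$ at real states. If $h_0$ vanished $\Pi$-almost everywhere, then $h=\T h$ would vanish. So by \eqref{equiv}, $h=\T h>0$ at every real state.

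Lemma \ref{bounds} shows that
\begin{equation}\label{small}
\|\T1_B\|\to0\quad\text{as }\Pi(B)\to0,\qquad B\subset\Omega.
\end{equation}
Taking $B=\{h_0<\delta\}$ with $\delta$ small gives $\T1\le\frac12+ch$ at real states. By iteration,
\begin{equation}\label{drift}
\T^i1\le2^{-i}+2ch.
\end{equation}
So the powers of $\T$ are bounded. For $0<z<z_0$ we have $\T(z)^i1\le(z/z_0)^i\T^i1$, so the pole at $z_0$ is simple.

Suppose now that $\T(\chi z_0)f=f\ne0$ with $|\chi|=1$. We show that $\chi=1$ and that $f$ is a multiple of $h$. By \eqref{distort} and \eqref{drift}, $|f|\le ch_0$. Hence on the real points of $\D_0$, the ratio $f/h$ is bounded and Lipschitz in $\sigma$, uniformly in $\theta$. Let $x_i=(\theta_i,\sigma_i)$ be the Markov chain with transition operator $h^{-1}\T(h\,\cdot)$. Then
\[ S_i=\chi^{|\theta_1|+\dots+|\theta_i|}(f/h)(x_i) \]
is a bounded martingale. Call its limit $S$.

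Start the chain from $(\theta,\sigma)$ and from $(\theta,0)$. By the discussion before \eqref{distort}, the two laws of the frozen paths have bounded densities with respect to each other, and $S$ is the same function of the frozen paths under both. So the variance of $S$ from $(\theta,\sigma)$ is comparable to its variance $\Delta(\theta)$ from $(\theta,0)$. Martingale convergence then gives $\Delta(\theta_i)\to0$ in mean. On the other hand, the probability that $\theta_i\in B$ is
\[ \T^i(h1_B)(x_0)/h(x_0)\le c\|\T1_B\|/h(x_0). \]
By \eqref{small}, it follows that $\Delta$ vanishes on a set of positive $\Pi$-measure.

Start the chain from a block in that set. Then $S$ is a constant $y$, so almost surely $S_1=y$ and $\Delta(\theta_1)=0$. Where $\Delta$ vanishes, $f/h$ does not depend on the real state. By \eqref{equiv}, therefore, $\chi^{|\theta'|}(f/h)(\theta',\cdot)=y$ for $\Pi$-almost every $\theta'$. Taking the mean of $S_1$ from an arbitrary starting point gives $f=yh$ at the real points of $\D_0$, hence everywhere. Thus $y\ne0$, and $\chi^t=1$ for every $t$ with $\Prob_*(b_1=t)>0$.

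There are two consecutive such $t$. Indeed, with positive $\Prob_*$-probability level $4$ is not nice, and then the $L$th nice level in $[4,\infty)$ equals $b_1$. By stationarity, that level has the law of $b_1-1$. So $\chi=1$.

At any pole $z$, the leading Laurent coefficient of $\U$ takes values in the kernel of $1-\T(z)$. So $z_0$ is the only pole on its circle, and the limit has the stated form. The functional $h^*$ is nonnegative on functions that are nonnegative at real states, and it satisfies $h^*(1)=1$ and $h^*\T=h^*$. By \eqref{small}, $h^*(1_{\{f_0\ge\delta\}})\to1$ as $\delta\to0$. This gives the last assertion.
\end{proof}

\subsection{The expansion}

Set $\xi=\log z_0<R_1$. The coefficients $\U_i$ of $\U$ satisfy $\|\U_i\|\le ce^{-\xi i}$. We first make the dependence on $m$ explicit.

\begin{lemma}\label{unif}
We have $\|g_t\|+|r_t|\le c\|F\|_\infty e^{-\xi m-R_1t}$, with $c$ independent of $m$.
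\end{lemma}

\begin{proof}
Write $g^1_t$ for $g_t$ when $F=1$ and $m=1$. For $x\ge5$, define $\bar g_x$ like $g_t$, but with $F=1$, final level $b+x$, and no restriction on $\theta'$. The state $\sigma=0$ describes a walker started with density $\psi$ and killed on level $a$. Decomposing for this walker as in \eqref{renewal} gives
\[ \bar g_x(\theta,0)=\sum_{i+t=\lfloor x\rfloor-5}\U_ig^1_t(\theta,0). \]
With \eqref{relative}, this shows that $\|\bar g_x\|\le ce^{-\xi x}$. Now take $x=n+m-b$ and split the right side of \eqref{gbound} according to $|\theta'|$. We get
\[ \|g_t\|\le c\|F\|_\infty\Big(\sum_{t<i<t+m}\|\T_i\|\,\|\bar g_{x-i}\|+\|g^1_{t+m-1}\|\Big)\le c\|F\|_\infty e^{-\xi m-R_1t}. \]
The same splitting, with $\alpha_i$ in place of $\T_i$, bounds $r_t$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main1}]
For every real $n$, with $\ell=\lfloor n\rfloor-4$, let $\M_n(\gamma,F)$ be minus the sum of the residues of $z^{-\ell-1}\alpha(z)\U(z)g(z)$ at the poles of $\U$ in $|z|\le e^R$. Choose $R_2\in(R,R_1)$ so that $\U$ has no pole in $e^R<|z|\le e^{R_2}$. Cauchy's formula, \eqref{renewal} and Lemma \ref{unif} give
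\begin{equation}\label{cauchy}
|q_{n+m}(\gamma,F)-\M_n(\gamma,F)|\le c\|F\|_\infty e^{-\xi m-R_2n},\qquad n\ge5.
\end{equation}
Along each progression $n\in s+\Z$, the sequence $\M_n$ is an exponential polynomial whose bases have modulus at least $e^{-R}$. It remains to remove the dependence on $s$.

A nonzero sequence of this kind is not $o(e^{-Rn})$, so \eqref{cauchy} determines $\M_n$. It follows that $\M_n$ is measurable in $n$ and that
\[ \M_n(e^{-s}\gamma,F)=\M_{n+s}(\gamma,F),\qquad s\ge0. \]
Let $\mathcal V$ be the span of the functions $\gamma\mapsto\M_n(\gamma,F)$, over all $n$, $m$ and $F$. It has finite dimension, because the principal parts of $\U$ have finite rank. Its elements are bounded if $\lambda>0$. The substitutions $\gamma\mapsto e^{-s}\gamma$ map $\mathcal V$ onto itself and form a measurable semigroup. So they equal $e^{-s\mathsf A}$ for some linear map $\mathsf A$ of $\mathcal V$, and
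\[ \M_n(\cdot,F)=e^{-n\mathsf A}\M_0(\cdot,F),\qquad\|\M_0(\cdot,F)\|_{\mathcal V}\le c\|F\|_\infty e^{-\xi m}. \]
The Jordan form of $\mathsf A$ now gives an expansion in terms $P_j(n)e^{-\xi_jn}$, with the stated bounds. Each $e^{\xi_j}$ is a pole of $\U$. By uniqueness, the terms do not depend on $R,M,L$.

By Proposition \ref{pf}, the pole $z_0$ contributes a multiple of $\alpha(z_0)h\ge0$. The multiple is positive for $F=1$, because $g(z_0)\ge g_0\ge g_0(\cdot,0)/c>0$ at real states. If $q_2(\gamma)>0$, then with positive probability $Z_2>0$ and no frozen path returns to level $1$ after $T_2$. On that event $u\ne0$ and $\Gamma\cap K'=\emptyset$, so $\alpha(z_0)h>0$.

The part of $\mathcal V$ belonging to $z_0$ is thus a line spanned by a nonnegative function. Hence $\mathsf A$ acts on it by the real number $\xi$, and all other eigenvalues of $\mathsf A$ have larger real part. The leading term is $Q(\gamma)\nu(F)e^{-\xi n}$, where we normalize by $\nu(1)=1$. For each $m$, $\nu$ is the limit in variation of the probability laws $q_n(\gamma_0,\cdot)/q_n(\gamma_0)$. So these limits form a consistent family of probability laws.
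\end{proof}

\subsection{Analyticity}

\begin{proof}[Proof of Theorem \ref{main2}]
Proposition \ref{neg} gives $\lambda_*<0$. Fix $\lambda>\lambda_*$, and let $\T(z,\tilde\lambda)$ be the operator with exponent $\tilde\lambda$ and the same nice levels. By Lemma \ref{bounds} it is jointly holomorphic for $|z|<e^{R_1}$ and $\tilde\lambda$ near $\lambda$. By Propositions \ref{compact} and \ref{pf}, $1$ is an isolated eigenvalue of $\T(z_0,\lambda)$. It is algebraically simple, because the eigenspace is a line and the powers are bounded. So it continues to a holomorphic eigenvalue $\varrho(z,\tilde\lambda)$ \citep[Chapter VII]{Kato}. Since the pole of $\U$ is simple, $\partial_z\varrho(z_0,\lambda)\ne0$. The equation $\varrho=1$ therefore has a holomorphic solution $z(\tilde\lambda)$ near $z_0$.

For $\tilde\lambda$ close to $\lambda$, this is the only point of a fixed disk $|z|\le z_0+\delta$ at which $1-\T(z,\tilde\lambda)$ is not invertible. For real $\tilde\lambda$ the proof of Theorem \ref{main1} applies with these nice levels, and shows that $z(\tilde\lambda)=e^{\xi(k,\tilde\lambda)}$.
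\end{proof}

\section{Invariant measure}\label{sec:inv}

We now prove Theorem \ref{main3}. Let $k=\lambda=1$ and write $W^2=X$. We use three estimates from \citet[Proposition 2.8, Corollary 3.5 and Lemma 3.1]{LV}.
\begin{itemize}
\item Two paths started anywhere in $\overline\ball_0$ are disjoint up to level $n$ with probability at most $ce^{-\xi n}$.
\item $q_n(\og)\asymp q_1(\og)e^{-\xi n}$, uniformly in $\og\in\state$ and $n\ge1$.
\item (Separation.) Given $A_n$, with probability at least $c$ the first curve of $\og_n$ lies in $\ball_{-1/2}\cup\{x_1>0\}$ and ends in $\{x_1\ge e^{-1/16}\}$, and the second satisfies the mirror image of these conditions.
\end{itemize}

\subsection{The bound \texorpdfstring{$\beta\le1$}{beta<=1}}

Positivity of $\beta$ follows from Theorem \ref{main1}. For the upper bound we detect a small translation of the starting points. Let $\og$ consist of the segments from $0$ to $(\pm\frac45,0,\frac35)$. Brownian motion does not hit these segments, so only their tips matter. Scale by $e^{-n}$, and let $a>0$ be small.

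Let $\tau^i$ be the first time $W^i$ reaches $\{|x_1|=2a\}$. Let $B$ be the event that the two paths stopped at these times are disjoint, and let $r$ be their maximal modulus. Let $E$ be the event that $W^1$ reaches $\{x_1=2a\}$ before $\{x_1=-a\}$, and that $W^2$ does the mirror image. Put
\[ \Phi=x_3\big(W^1(\tau^1)\big)\min\{1,(2-4r)^+\}\,1_E. \]
Let $E'$ be the event that after these times $W^1$ stays in $\{x_1>a\}$ and $W^2$ stays in $\{x_1<-a\}$ until they reach the unit sphere. Let $F$ be $\Phi1_{E'}$ divided by the conditional probability of $E'$ given $W^1(\tau^1),W^2(\tau^2)$. This is an $m$-observable if $e^{-m}<a$. On $E\cap E'$ the later parts create no intersection, so $q_n(\og,F)=\E[\Phi;B]$.

Translate both paths down by $\epsilon=\frac35e^{-n}$ in the $x_3$ direction. This does not change $B$ or $E$, and it makes the expectation vanish by reflection symmetry. Subtracting, we find for large $n$ that
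\[ q_n(\og,F)\ge\epsilon\,\big[\Prob(B\cap E,\ r\le\tfrac14)-4\,\Prob(B,\ r\ge\tfrac15)\big]. \]
Apply the Markov property when the paths reach radius $a$. By separation, the first probability is at least $c\,q_{n+\log a}(\og)$, with $c$ independent of $a$. The second is at most $o(1)\,q_{n+\log a}(\og)$ as $a\to0$, since one path must reach radius $1/5$ inside a slab of width $4a$. For a small fixed $a$ we obtain $q_n(\og,F)\ge ce^{-(\xi+1)n}$.

On the other hand, $F$ is odd under $x_3\mapsto-x_3$. The law $\nu$ is invariant under this reflection, because it does not depend on the initial configuration. So $\nu(F)=0$. By Theorem \ref{main1}, some $\xi_j$ with $\re\xi_j\le\xi+1$ must occur.

\subsection{The rate of convergence}

Theorem \ref{main1} with $R=\xi+\beta$ shows that for $\og\in\state$, an $l$-observable $f$, and $j\ge l+5$,
\begin{equation}\label{first}
|e^{\xi j}q_j(\og,f)-Q(\og)\nu(f)|\le c\|f\|_\infty(j-l)^de^{-\beta(j-l)}.
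\end{equation}
Taking $f=1$ gives the first estimate of Theorem \ref{main3}.

For the second, let $\Psi$ be a function of $\pi_m\og_n$ with $|\Psi|\le1$, and put $j=n-m$. We may assume $j\ge7$. Define the \emph{depth} to be the least integer $l\ge1$ such that neither path enters $\overline\ball_{j-l}$ between its times $T_j$ and $T_n$. For $l\le j-5$, the Markov property at the times $T_j$ gives
\[ \E[\Psi;\ A_n,\ \text{depth}=l]=q_j(\og,f_l), \]
where $f_l$ is an $l$-observable that does not depend on $j$ or $\og$.

If the depth is at least $l$, one path visits level $j-l+1$, which has probability at most $e^{1-l}$. From its next visit to level $j$ it must still avoid the other path up to level $n$. Hence $\|f_l\|_\infty\le ce^{-l-\xi m}$, and depths greater than $j-5$ contribute $O(e^{-j-\xi n})$ in total. Summing \eqref{first} over $l$ and using $\beta\le1$, we get
\[ \Big|e^{\xi n}\E[\Psi;A_n]-Q(\og)\,e^{\xi m}\sum_{l\ge1}\nu(f_l)\Big|\le c\,j^{d+1}e^{-\beta j}. \]
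Apply this to $\og_1$ and integrate over $A_1$. Since $Q(\og)=e^\xi\E[Q(\og_1);A_1]$, this multiplies the right side by $c\,q_1(\og)$. Now divide by $e^{\xi n}q_n(\og)\asymp q_1(\og)$, and use the same bound for $\Psi=1$. We conclude that $\pi_m\mu_n(\og)$ is within $cj^{d+1}e^{-\beta j}$ of its limit, which is $\pi_m\nu$. This is the second estimate.

Finally, choose $\og$ and an $m$-observable $F$ for which a term with $\re\xi_j=\xi+\beta$ is nonzero. Then $e^{\xi n}q_n(\og,F)-Q(\og)\nu(F)$ is not $o(e^{-\beta n})$. Since $F$ is a function of $\pi_m\og_n$, the two quantities in Theorem \ref{main3} cannot both be $o(e^{-\beta n})$. \qed

\section{Future directions}

Theorem \ref{main3} identifies the optimal rate as a spectral gap, but it gives no numerical lower bound for $\beta$. We have not determined whether the $\xi_j$ are real, or whether polynomials of positive degree occur. We also leave open the value of $\lambda_*$, including whether it is finite, and the behavior at $\lambda_*$ if it is. It would be useful to have a version of Theorem \ref{main1} for random walks, since correction terms of this kind are assumed when exponents are fitted to simulations, as in \citet{Shi}.

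\end{document}
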